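\documentclass[11pt, oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\bB}{\mathbf B}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
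\newtheorem{defn}[Theorem]{Definition}
\numberwithin{equation}{section}

\title{Lagrangian Embeddings and Exotic Smooth Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the existence of a Lagrangian embedding into $\C^n$ is not determined by the underlying topological manifold and its tangent bundle. For every $n\geq 10$ we construct two homeomorphic closed parallelizable $n$-manifolds, one of which has a Lagrangian embedding into $\C^n$ while the other has none. No condition is placed on the Maslov class or the area class of the embedding. The obstruction is a component of the normal invariant of the smooth structure. We obtain it by computing the bordism class of a moduli space of Maslov four discs in two ways.
\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{0.4em}

\section{Introduction}\label{sec:intro}

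A basic problem in symplectic topology is to decide which closed $n$-manifolds $L$ admit a Lagrangian embedding into $\C^n$. The bundle $TL\otimes\C$ has to be trivial, and by the Gromov--Lees theorem \cite{Lees} this is enough for a Lagrangian immersion. We study whether the passage from an immersion to an embedding can be obstructed by the smooth structure of $L$.

Holomorphic discs give several obstructions to embeddings. Gromov \cite{Gromov} proves that $b_1(L)>0$. Fukaya \cite{Fukaya} and Irie \cite{Irie} obtain restrictions from the homology of the free loop space, and use them to classify the prime orientable Lagrangians in $\C^3$. Damian \cite{Damian1,Damian2} restricts the universal cover of a monotone Lagrangian, and Li \cite{Li} has recently excluded connected sums of aspherical spin manifolds of even dimension. On the flexible side, Ekholm--Eliashberg--Murphy--Smith \cite{EEMS} embed $M\#(S^1\times S^2)$ for every closed orientable three-manifold $M$. The obstructions listed here depend only on the homotopy type of $L$.

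Smooth structures are known to matter in more constrained problems. In response to Arnold's question on cotangent bundles, Abouzaid \cite{Abouzaid} proves that a Lagrangian homotopy sphere in $T^*S^{4k+1}$ bounds a parallelizable manifold, which he builds from a high-dimensional moduli space. This was extended in \cite{EKS}. Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK} show that the normal invariant of a closed exact Lagrangian in a cotangent bundle is $2$-torsion. The work closest to ours is that of Ekholm--Smith \cite{ES}, who use discs on monotone Lagrangians in $\C^{2k}$ to show, for $k>2$, that an exotic $2k$-sphere has no Lagrangian immersion with a single transverse double point. None of these results excludes a manifold from $\C^n$ altogether. To our knowledge, it has remained open whether a change of smooth structure that preserves the tangent bundle can do so.

\subsection{Main result}

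The main result of this paper is that it can.

\begin{Theorem}[Dependence on the smooth structure]\label{thm:main}
For every $n\geq 10$ there are two homeomorphic, closed, connected, parallelizable smooth $n$-manifolds $L_0$ and $L$ such that $L_0$ has a Lagrangian embedding into $\C^n$ and $L$ does not.
\end{Theorem}

The theorem comes from an obstruction that applies in the following situation.
\begin{enumerate}[label={[\textbf{C}\arabic*]}]
\item $N$ is a closed, connected, aspherical, stably parallelizable smooth manifold of dimension $n-1\geq 5$, and $L_0=S^1\times N$, where $S^1=\R/\Z$.
\item $b_1(N)=0$.
\item The centralizer of every non-trivial element of $\pi_1(N)$ is free abelian of rank less than $\frac12\dim N$.
\item $L$ is a parallelizable smooth manifold and $h:L\to L_0$ is a homeomorphism.
\end{enumerate}
Manifolds $N$ satisfying [\textbf C1--3] exist in every dimension at least five, see Lemma \ref{lem:N}. The product $L_0$ always has a Lagrangian embedding into $\C^n$. Indeed $N$ has a Lagrangian immersion into $\C^{n-1}$, and by Audin--Lalonde--Polterovich \cite{ALP} the product of an immersed and an embedded closed Lagrangian can be embedded.

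The homeomorphism $h$ has a normal invariant $\eta(h)$ in the abelian group
\begin{equation}\label{eq:split}
[L_0,G/O]=[N,G/O]\oplus[S^1\wedge N_+,G/O].
\end{equation}
The first summand consists of the classes pulled back from $N$, and the second of the classes that vanish on $\{0\}\times N$.

\begin{defn}
The \emph{circle component} $\tau(\nu)$ of a class $\nu\in[L_0,G/O]$ is its projection to the second summand of \eqref{eq:split}.
\end{defn}

\begin{Theorem}[Obstruction]\label{thm:obstruction}
Let $N,L,h$ be as in \emph{[\textbf C1--4]}. If $L$ has a Lagrangian embedding into $\C^n$, then
$$2\,\tau(\eta(h))=0.$$
\end{Theorem}

Write $\Theta_n$ for the group of homotopy $n$-spheres and $bP_{n+1}$ for the subgroup of those that bound parallelizable manifolds \cite{KM}.

\begin{cor}\label{cor:sum}
Let $N$ satisfy \emph{[\textbf C1--3]}, and let $\Sigma\in\Theta_n$ satisfy $2\Sigma\notin bP_{n+1}$. Then $(S^1\times N)\#\Sigma$ is parallelizable, and it has no Lagrangian embedding into $\C^n$. It also has no Lagrangian embedding, exact or not, into $T^*(S^1\times N)$.
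\end{cor}

For example, one can take $\Sigma$ of order three in $\Theta_{10}\cong\Z/6$.

\begin{remark}
Only the circle component can be obstructed. If $N'$ is any stably parallelizable smoothing of $N$, then $S^1\times N'$ embeds by the same construction as $L_0$.
\end{remark}

\begin{remark}
We obtain no information when $2\Sigma\in bP_{n+1}$. We also do not treat $T^n\#\Sigma$. Condition [\textbf C2] forces every embedding to be monotone, and [\textbf C3] isolates a single class of Maslov two discs. Both conditions fail for tori.
\end{remark}

\subsection{Balanced discs}

We explain the idea of the proof. Suppose that $L\subset\C^n$ is Lagrangian, and let $t\in\pi_1(L)$ be the class of the circle factor. We normalize the parametrization of a holomorphic disc with boundary class $t^k$ by asking the first $k$ moments of its area measure to vanish. For $k=1$ this is the usual conformal barycenter condition, as in \cite{DE}. For $k=1,2$ the resulting space of \emph{balanced} discs is compact and has expected dimension $n$. After perturbation it gives a degree one normal map $p_k:M_k\to L$.

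Both balancing conditions are invariant under rotation of the disc. Up to homotopy, rotation covers the circle action on $L_0$, which is smooth. This constrains the normal invariants of $h\circ p_1$ and $h\circ p_2$. On the other hand, we can deform the condition for $k=2$, without losing compactness, until it pulls the disc apart into two Maslov two discs. This identifies $M_2$ with the fiber product $M_1\times_LM_1$. The first computation uses the smooth structure of $L_0$ and the second uses that of $L$, so together they compare the two. One may regard the comparison as a bordism version of the Maurer--Cartan equation in \cite{Fukaya}.

\subsection{Outline of the paper}

In Section \ref{sec:normal} we recall normal invariants and the bordism class of a Fredholm map. In Section \ref{sec:moduli} we define the spaces of balanced discs and prove that they are compact. In Section \ref{sec:rotation} we use the rotation symmetry and compute the degree of $p_1$. In Section \ref{sec:gluing} we prove the gluing result. In Section \ref{sec:proof} we prove Theorem \ref{thm:obstruction} and construct the examples.

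\section{Normal Maps and Fredholm Maps}\label{sec:normal}

In this section we collect the standard topological facts that we use.

\subsection{Normal invariants}

Let $X$ be a closed, connected, orientable smooth manifold. A \emph{normal map} to $X$ consists of a closed manifold $M$ of the same dimension, a map $p:M\to X$, a stable vector bundle $\xi$ over $X$, and a stable isomorphism $TM\cong p^*\xi$. Two normal maps are \emph{equivalent} if they become bordant once their bundles are identified by some stable isomorphism. If $\xi$ is orientable, then $p$ has a degree, defined up to sign. Equivalence classes of degree $\pm1$ are classified by the normal invariant $\eta(p)\in[X,G/O]$, see \cite{MM,Wall}. A homotopy equivalence is a normal map in a canonical way.

We give $G/O$ its Whitney sum infinite loop structure. The following rules hold.
\begin{enumerate}[label=(N\arabic*)]
\item The transverse fiber product, with the bundle $\xi+\xi'-TX$, satisfies $\eta(p\times_Xp')=\eta(p)+\eta(p')$.
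\item $\eta(\id_{S^1}\times p)=\pr^*\eta(p)$, where $\pr:S^1\times X\to X$ is the projection.
\item If $g:X\to X'$ is a homotopy equivalence, then $\eta(g\circ p)=\eta(g)+(g^{-1})^*\eta(p)$. If $g$ is a diffeomorphism, then $\eta(g)=0$.
\end{enumerate}
Indeed, Atiyah duality turns a degree one normal map into a Thom class in the stable cohomotopy of the Thom spectrum of $\xi-TX$. Fiber products correspond to products of Thom classes, and (N3) is the projection formula.

\subsection{Fundamental cycles}\label{ssec:cycles}

The construction below goes back to Smale and Elworthy--Tromba \cite{ET}. Let $F:\B\to Y$ be a smooth Fredholm map from a Hilbert manifold to a Hilbert space. A finite-dimensional subspace $V\subset Y$ is \emph{sufficient} over $C\subset\B$ if $\im dF_x+V=Y$ for all $x\in C$. Such a $V$ exists when $C$ is compact, and the index bundle $\ind F$ is represented over $C$ by $dF^{-1}(V)-V$. A \emph{cycle} is a closed manifold $M$ with a map to $\B$ and a stable isomorphism between $TM$ and the pullback of $\ind F$.

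\begin{defn}[Fundamental cycle]
Suppose that $Z=F^{-1}(0)$ is compact. Choose $V$ sufficient over $Z$, and a compact neighborhood $\T$ of $Z$ in $F^{-1}(V)$ over which $V$ is still sufficient. Then $\T$ lies in a finite-dimensional manifold. The preimage of a small regular value of $F:\T\to V$ is a cycle, which we call a \emph{fundamental cycle} of $F$.
\end{defn}

Its bordism class is independent of the choices, and it has two further properties.
\begin{enumerate}[label=(F\arabic*)]
\item It is unchanged under a smooth homotopy of Fredholm maps whose total zero set is compact.
\item Let $F':\B'\to Y'$ be another Fredholm map with compact zero set. Suppose that $F\circ j=\iota\circ F'$, where $j$ is smooth and $\iota$ is a bounded linear injection. Assume that $j$ is a bijection on zero sets, and that at every point $(dj,\iota)$ induces isomorphisms on the kernels and cokernels of the derivatives. Then $j^*\ind F\cong\ind F'$, and $j$ sends a fundamental cycle to a fundamental cycle.
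\end{enumerate}
For (F2), observe that $j$ is a diffeomorphism between neighborhoods of the zero sets in $F'^{-1}(V)$ and $F^{-1}(\iota V)$.

\begin{remark}\label{rem:compact}
Suppose that $p:\B\to X$ is a homotopy equivalence with inverse $s$, and that the index of $F$ is $\dim X$. A cycle $M\to\B$ then gives a normal map to $X$ with bundle $s^*\ind F$. This only uses the index bundle over a compact set, namely the union of $s(X)$ and the track of $M$ under a homotopy $\id\simeq s\circ p$. Since equivalence of normal maps allows any isomorphism of bundles, it will be enough to compare index bundles over a prescribed compact set.
\end{remark}

\section{Moduli Spaces of Balanced Discs}\label{sec:moduli}

In this section we write holomorphic discs as zeros of a Fredholm map and impose the balancing conditions. From here until the end of Section \ref{ssec:obstruction} we assume [\textbf C1--4] and fix a Lagrangian embedding $L\subset\C^n$.

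\subsection{Monotonicity}

Identify $\pi_1(L)$ with $\langle t\rangle\times\pi_1(N)$ using $h$. The theorem of Fukaya and Irie \cite[\S3]{Irie} states that a closed, oriented, spin, aspherical Lagrangian in $\C^n$ has a class in $H_1(L;\Z)$ of Maslov index two and positive area. By [\textbf C2] the Maslov class and the area class both vanish on $\pi_1(N)$. The Maslov class is even because $L$ is orientable. Hence one of $t^{\pm1}$ has Maslov index two and positive area.

Reversing the circle does not affect the conclusion of Theorem \ref{thm:obstruction}. After doing so if necessary, and rescaling $L$, we may assume that every element $t^kg$ with $g\in\pi_1(N)$ has Maslov index $2k$ and area $k$. In particular, $L$ is monotone.

We use Gromov compactness in the following form \cite{Frauenfelder}. A sequence of holomorphic discs of area $k$ has a subsequence converging smoothly, away from finitely many boundary points, to a possibly constant disc $u$. The area measures converge to the area measure of $u$ plus atoms of positive integer mass at those points.

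\subsection{The equation on the real line}

The normal bundle of $L$ is isomorphic to $TL$, so it is trivial. Choose a tubular neighborhood $U$ and a submersion $\phi:U\to\R^n$ with $L=\phi^{-1}(0)$. Write
$$d\phi_y(v)=\re(\Lambda(y)v),$$
where $\Lambda(y)$ is a complex $n\times n$ matrix. It is invertible along $L$ because $L$ is totally real. Shrinking $U$, we assume that $\phi$, $\Lambda$, $\Lambda^{-1}$ and their derivatives are defined and bounded on $U$.

Let $H$ be the Sobolev space $H^1(\R;\C^n)$. Write $H=H_+\oplus H_-$ for the splitting into positive and negative frequencies, with projections $\Pi_\pm$. Thus $H_+$ consists of boundary values of holomorphic functions on the upper half-plane $\HH$. Set
\begin{gather*}
\B=\{(c,f)\in L\times H\mid c+f(\R)\subset U\},\qquad Y=H_-\oplus H^1(\R;\R^n),\\
A:\B\to Y,\qquad A(c,f)=\big(\Pi_-f,\ \phi(c+f)\big).
\end{gather*}
The map $A$ is smooth. We regard $c+f$ as a loop in $U$ with value $c$ at $\infty$. The projection $p:\B\to L$, $p(c,f)=c$, is a fiber bundle, and it is a model for the evaluation map on the free loop space of $L$. Let $\B_k\subset\B$ consist of the loops of Maslov index $2k$.

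Let $\mathcal Pf$ denote the harmonic extension of $f$ to $\HH$, and identify $\HH$ with the unit disc $\D$ by
$$\kappa(z)=\frac{z-i}{z+i},\qquad \kappa(\infty)=1.$$
If $A(c,f)=0$, then $u=c+\mathcal Pf$ is a continuous holomorphic disc of finite area with boundary on $L$, so it is smooth on the closed disc. Conversely, a smooth disc satisfies $u-u(\infty)=O(|z|^{-1})$ and $u'=O(|z|^{-2})$, so it gives a zero of $A$.

The derivative of $A$ at $x=(c,f)$ in the direction of $H$ is
$$D_xv=\big(\Pi_-v,\ \re(\Lambda(c+f)v)\big).$$
For a matrix function $Q$ that is a constant plus an $H^1$ function, define the Hankel operator
$$\mathsf H_Qv=\Pi_+\big(Q\,\overline{\Pi_+v}\big).$$
It vanishes if $Q$ is constant, and its norm on $H$ is at most $\mathrm{const}\,\|Q-Q(\infty)\|_{H^1}$. If $Q-Q(\infty)$ has a bounded, compactly supported Fourier transform, then in frequency space $\mathsf H_Q$ has a bounded, compactly supported integral kernel. By density, $\mathsf H_Q$ is compact for every $Q$.

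\begin{lemma}[Fredholm property]\label{lem:fredholm}
Let $x=(c,f)\in\B$ and $Q=(\Lambda^{-1}\overline\Lambda)(c+f)$. Then
\begin{equation}\label{eq:estimate}
\|v\|\leq \mathrm{const}\,\big(\|D_xv\|+\|\mathsf H_Qv\|\big),
\end{equation}
with a constant depending only on an upper bound for $\|f\|$. If $x\in\B_k$ and $k\geq 0$, then $D_x$ is Fredholm of index $2k$.
\end{lemma}

\begin{proof}
Put $g=\re(\Lambda v)$, so that $v+Q\bar v=2\Lambda^{-1}g$. Applying $\Pi_+$ gives
$$\Pi_+v=2\Pi_+(\Lambda^{-1}g)-\Pi_+\big(Q\,\overline{\Pi_-v}\big)-\mathsf H_Qv.$$
This proves \eqref{eq:estimate}, since $H^1(\R)$ is a Banach algebra. Thus the operator is semi-Fredholm for every invertible matrix function of the form constant plus $H^1$, and its index depends only on the winding number of the determinant. So we may replace $\Lambda$ by $\mathrm{diag}(\kappa^{-k},1,\dots,1)$.

The scalar equation $\re(\kappa^{-k}v)=g$ has the positive-frequency solution $v=2\kappa^k\Pi_+g$, so this operator is onto. By Schwarz reflection, its kernel is given by $\kappa^{-k}v=iP(z)/(z^2+1)^k$, with $P$ a real polynomial of degree less than $2k$.
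\end{proof}

\subsection{Balancing}

For $f\in H$ define a measure on $\HH$ by $\mu_f=|\partial_z\mathcal Pf|^2\,dx\,dy$. Its total mass $m(f)$ is at most $\mathrm{const}\,\|f\|^2$. At a zero of $A$ it is the area measure of the disc. For $R\geq0$, put
$$\kappa_\pm(z)=\kappa(z\mp R),\qquad a_R=\kappa_+(-R+i)=\frac{R}{R-i}.$$

\begin{defn}[Balanced discs]
Let
$$\psi(f)=\int\kappa\,d\mu_f,\qquad \Psi_R(f)=\Big(\int\kappa_+\,d\mu_f-a_R,\ \int\kappa_+\kappa_-\,d\mu_f\Big).$$
A \emph{balanced disc} is a zero of one of the maps
$$F_1=(A,\psi):\B_1\to Y\oplus\C,\qquad F_{2,R}=(A,\Psi_R):\B_2\to Y\oplus\C^2.$$
\end{defn}

These are smooth Fredholm maps of index $n$, and $F_{2,R}$ depends smoothly on $R$.

\begin{lemma}[Compactness]\label{lem:compact}
The zero set of $F_1$ is compact. For every $R_0$, the set of pairs $(R,x)$ with $0\leq R\leq R_0$ and $F_{2,R}(x)=0$ is compact.
\end{lemma}

\begin{proof}
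Smooth convergence on the closed disc implies convergence in $\B$. So it is enough to show that a limit $\mu$ of area measures has no atom. The balancing conditions pass to the limit.

For $F_1$, an atom would carry the whole mass. Since $|\kappa|=1$ on the boundary, this contradicts $\int\kappa\,d\mu=0$.

For $F_{2,R}$, use the coordinate $w=\kappa_+(z)$ for the limiting value of $R$, and put $a=a_R$, so that $|a|<1$. The conditions become
$$\int w\,d\mu=a,\qquad\int B\,d\mu=0,\qquad\text{where } B(w)=w\,\frac{w-a}{1-\bar aw}.$$
Suppose that $\mu=\delta_\zeta+\mu'$ with $|\zeta|=1$ and $\mu'$ a probability measure. Then $|\int B\,d\mu'|=1$, so $\mu'$ is supported on the boundary. By the description of Gromov limits, $\mu'=\delta_{\zeta'}$ with $|\zeta'|=1$. The first condition gives $a=\zeta+\zeta'$. Substituting this in $B$, we find $B(\zeta)=\zeta'^2$ and $B(\zeta')=\zeta^2$. The second condition now gives $\zeta'=\pm i\zeta$. Hence $|a|=\sqrt2$, which is a contradiction.
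\end{proof}

Because $L$ is aspherical, the component $\B(g)\subset\B$ of loops freely homotopic to $g$ is an Eilenberg--MacLane space for the centralizer of $g$. In particular $p:\B(t^k)\to L$ is a homotopy equivalence.

\begin{defn}
Let $p_1:M_1\to L$ and $p_2:M_2\to L$ be the normal maps given by the fundamental cycles of $F_1|_{\B(t)}$ and $F_{2,R}|_{\B(t^2)}$.
\end{defn}

By Lemma \ref{lem:compact} and (F1), the equivalence class of $p_2$ does not depend on $R$.

\section{Rotation and Degree}\label{sec:rotation}

In this section we set $R=0$ and move the equation to the unit circle, where its rotation symmetry is visible. We then compare $p_1$ with the usual count of Maslov two discs.

\subsection{The equation on the circle}

For $k=1,2$, let $\LL_k\subset H^1(\partial\D;\C^n)$ be the open set of loops in $U$ of class $t^k$. Let $\mathcal O\subset H^1(\partial\D;\C^n)$ be the subspace of loops with no negative Fourier modes. Define $\mu_\gamma$ from the harmonic extension of $\gamma$ as before, and put
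$$\Phi_k(\gamma)=\Big([\gamma],\ \phi\circ\gamma,\ \Big(\int w^j\,d\mu_\gamma\Big)_{1\leq j\leq k}\Big)\in \big(H^1(\partial\D;\C^n)/\mathcal O\big)\oplus H^1(\partial\D;\R^n)\oplus\C^k.$$
The first two components linearize to a classical Riemann--Hilbert problem of index $n+2k$, so $\Phi_k$ is Fredholm of index $n$. Evaluation at $1$, followed by the retraction $U\to L$, is a homotopy equivalence $\LL_k\to L$.

\begin{lemma}\label{lem:circle}
The normal map given by $\Phi_k$ is equivalent to $p_k$.
\end{lemma}

\begin{proof}
The zero set of $\Phi_k$ is compact by the proof of Lemma \ref{lem:compact}. Let $\Phi_k'$ be the restriction of $\Phi_k$ to the loops with $\gamma(1)\in L$, where we also restrict the second summand of the target to the functions vanishing at $1$. Since $\phi$ is a submersion, (F2) applies to the inclusion of $\Phi_k'$ in $\Phi_k$.

Next consider $j(\gamma)=(\gamma(1),\gamma\circ\kappa-\gamma(1))$. By Hardy's inequality, composition with $\kappa$ is a bounded injection from the $H^1$ functions on $\partial\D$ that vanish at $1$ into $H^1(\R)$. Its image is dense, as it contains the compactly supported smooth functions. It induces a bounded injection $\iota$ of the targets, again with dense image, and $(j,\iota)$ intertwines $\Phi'_k$ with $F_1$ or $F_{2,0}$. The map $j$ is a bijection on zero sets. The induced maps on kernels are injective, and those on cokernels are onto by density. The two indices are equal, so both maps are isomorphisms. Hence (F2) applies once more.
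\end{proof}

\subsection{Rotating the disc}

Define a diffeomorphism of $S^1\times L_0=S^1\times S^1\times N$ by
$$\alpha_k(\theta,s,y)=(\theta,s+k\theta,y).$$

\begin{prop}[Rotation invariance]\label{prop:rotation}
For $k=1,2$, the normal maps $\id\times(h\circ p_k)$ and $\alpha_k\circ(\id\times(h\circ p_k))$ to $S^1\times L_0$ are equivalent.
\end{prop}

\begin{proof}
The circle acts on $\LL_k$ by $(\theta\cdot\gamma)(w)=\gamma(e^{2\pi i\theta}w)$. It acts by linear isometries on the target of $\Phi_k$, and $\Phi_k$ is equivariant. Over an invariant compact set we can choose an invariant sufficient subspace $V$, consisting of $\C^k$ and trigonometric polynomials of bounded degree. Then $d\Phi_k^{-1}(V)$ and $V$ are equivariant bundles. Consequently the shear
$$\sigma(\theta,\gamma)=(\theta,\theta\cdot\gamma)$$
of $S^1\times\LL_k$ is covered by an automorphism of the pulled-back index bundle, over any invariant compact set.

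Choose the neighborhood $\T\subset\Phi_k^{-1}(V)$ to be invariant. The action on its interior is a continuous action by diffeomorphisms of a finite-dimensional manifold, so it is smooth \cite{MZ}. Let $M=\T\cap\Phi_k^{-1}(v)$ for a small regular value $v$. Then
$$\sigma(S^1\times M)=\{(\theta,\gamma)\in S^1\times\T\mid\Phi_k(\gamma)=\theta\cdot v\}.$$
The derivative of $\sigma$ is block triangular, and is homotopic to its diagonal part, which is the automorphism described above. Thus $S^1\times M$ and its image under $\sigma$ are the cycles cut out of $S^1\times\T$ by $\Phi_k-v$ and $\Phi_k-\theta\cdot v$. The linear homotopy between these two maps has no zeros near the frontier of $S^1\times\T$, so the cycles are bordant.

Finally, the homotopy equivalence $S^1\times\LL_k\to S^1\times L_0$ carries $\sigma$ to a map homotopic to $\alpha_k$. This can be checked on fundamental groups, because the target is aspherical, and it holds because the orbit of $\gamma$ evaluates to the loop $\gamma$, of class $t^k$. Remark \ref{rem:compact} completes the proof.
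\end{proof}

\subsection{Counting Maslov two discs}

The second half of the next proof is Damian's argument \cite{Damian1,Damian2}, with coefficients in an arbitrary prime field.

\begin{lemma}[Degree]\label{lem:degree}
The bundle of $p_1$ is orientable, and $p_1$ has degree $\pm1$.
\end{lemma}

\begin{proof}
For a generic compatible almost complex structure $J$, standard at infinity, and a generic point $q\in L$, let $n_g$ be the signed count of Maslov two discs with a boundary marked point at $q$ and boundary class $g\in\pi_1(L,q)$. We first check that $\deg p_1=\pm n_t$.

Harmonic extension, together with $[\gamma]\mapsto\bar\partial\mathcal P\gamma$, includes $\Phi_1$ in the map
$$u\mapsto\Big(\bar\partial u,\ \phi\circ u|_{\partial\D},\ \int w\,|\partial u|^2\Big),\qquad u\in H^{3/2}(\D;\C^n).$$
This inclusion satisfies (F2), because $\bar\partial$ is an isomorphism from the maps vanishing on $\partial\D$ onto $H^{1/2}$ modulo the antiholomorphic functions. The index bundle is therefore that of the usual Cauchy--Riemann problem, up to a trivial summand. It is orientable since $L$ is spin \cite[Chapter 8]{FOOO}.

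Replace $|\partial u|^2$ by $u^*\omega$ through the linear homotopy, which does not move the zeros, and then deform the complex structure to $J$. The zero set stays compact as in Lemma \ref{lem:compact}. The $J$-holomorphic discs with $u(1)=q$ form finitely many free orbits of $\mathrm{Aut}(\D,1)$. Parametrize an orbit by $a\in\D$. Up to a nowhere vanishing factor, the last component of our map is then
$$a\mapsto\int\frac{w-a}{1-\bar aw}\,u^*\omega.$$
This extends continuously by $-a$ on $\partial\D$, so it has degree one on every orbit. Hence $\deg p_1=\pm n_t$.

If $g\neq t$ has Maslov index two, then its centralizer has infinite index by [\textbf C3]. The number $n_g$ is the degree of the lift of an evaluation map, defined on a closed manifold, to the corresponding non-compact cover of $L$. So $n_g=0$.

Suppose that a prime $\ell$ divides $n_t$. Consider the Floer complex of $L$ and a Hamiltonian image of $L$, with local coefficients $\F_\ell[\pi_1(L)]$ on the first and $\F_\ell$ on the second. This is the lifted complex of \cite{Damian1}, and we refer to \cite{Zapolsky} for the signs. The only contribution to $\partial^2$ comes from Maslov two bubbles \cite{Oh}, and it equals $\pm(\sum n_gg-\sum n_g)=0$. So the homology is defined and invariant under Hamiltonian isotopy. It vanishes because $L$ is displaceable. On the other hand, Oh's spectral sequence computes it starting from the $\F_\ell$-homology of the universal cover of $L$ \cite{Damian1}. That homology is one-dimensional and so cannot cancel. Hence no prime divides $n_t$.
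\end{proof}

\section{Gluing}\label{sec:gluing}

In this section we let $R\to\infty$ and prove the following statement.

\begin{prop}[Splitting]\label{prop:split}
The normal map $p_2$ is equivalent to $p_1\times_Lp_1$.
\end{prop}

The norm on $H$ and the operators $\Pi_\pm$ are translation invariant, so pregluing is just addition of translates. We only glue at one large value of $R$, and need no smooth structure on a compactified moduli space.

\subsection{Pregluing}

Let $\bB=\B_1\times_L\B_1$, with points $x=(c,f_+,f_-)$. Put
$$\bA(x)=\big(A(c,f_+),A(c,f_-)\big),\qquad\bD_x=D_{(c,f_+)}\oplus D_{(c,f_-)}.$$
For a pair $v=(v_+,v_-)$ in $H\oplus H$ or $Y\oplus Y$, set
$$S_Rv=v_+(\,\cdot-R)+v_-(\,\cdot+R),$$
and write $S_Rx=(c,S_R(f_+,f_-))$. On any compact subset of $\bB$ the map $S_R$ takes values in $\B_2$ for large $R$. The first two derivatives of $A$ are bounded independently of $R$ on a neighborhood of fixed radius of its image. As $R\to\infty$ we have
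\begin{equation}\label{eq:superpose}
\|S_Rv\|\to\|v\|,\qquad A(S_Rx)-S_R\bA(x)\to0,\qquad D_{S_Rx}S_Rv-S_R\bD_xv\to0,
\end{equation}
uniformly for $x$ and $v$ in compact sets. Indeed, these are exact identities for large $R$ when all the functions have compact support, and the general case follows by approximation. For the same reason, the function $\chi=\Lambda^{-1}\overline\Lambda$ satisfies
\begin{equation}\label{eq:symbol}
\chi(c+S_R(f_+,f_-))-\chi(c)-S_R\big(\chi(c+f_+)-\chi(c),\ \chi(c+f_-)-\chi(c)\big)\to0\quad\text{in }H^1.
\end{equation}

The translates of $\partial_z\mathcal Pf_+$ and $\partial_z\mathcal Pf_-$ move apart in $L^2(\HH)$. Since $\kappa(\infty)=1$ and $a_R\to1$, it follows that $\Psi_R\circ S_R$ converges uniformly on compact sets to
$$\Psi_\infty(x)=\big(\psi(f_+)+m(f_-)-1,\ \psi(f_+)+\psi(f_-)\big).$$
Put $F_\infty=(\bA,\Psi_\infty)$. We have $m(f_-)=1$ wherever $\bA=0$. So $F_\infty$ is homotopic, with constant zero set, to $(\bA,\psi(f_+),\psi(f_-))$. In particular its zero set $Z$ is compact, and its fundamental cycle is bordant to the fiber product over $L$ of two fundamental cycles of $F_1$.

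Fix a fundamental cycle $M$ of $F_\infty$, defined using a subspace $V_0\oplus\C^2$ and a neighborhood $\T_0\subset\bA^{-1}(V_0)$ of $Z$. Let $C\subset\bB$ be any compact set containing $\T_0$. Choose a finite-dimensional subspace $V\supset V_0$ of $Y\oplus Y$ such that
$$\im\bD_x+V=Y\oplus Y\qquad\text{for all }x\in C.$$
This condition is open. So we can choose a compact neighborhood $\T$ of $\T_0$ in $\bA^{-1}(V)$ on which it holds, and we add $\T$ to $C$. Near $\T$ the set $\bA^{-1}(V)$ is a manifold that submerses to $L$, and the tangent space of the fiber at $x$ is
$$K_x=\bD_x^{-1}(V).$$
The same formula defines a vector bundle of rank $4+\dim V$ over all of $C$.

\subsection{Linear gluing}

\begin{lemma}\label{lem:weak}
Let $x_j\to x$ in $\bB$ and $R_j\to\infty$, and write $S_j=S_{R_j}$. Suppose that $v_j\in H$ is bounded and that $D_{S_jx_j}v_j-S_jy\to0$ for some $y\in Y\oplus Y$. Then there is $v\in H\oplus H$ with $\bD_xv=y$ such that $v_j-S_jv\to0$ in norm along a subsequence.
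\end{lemma}

\begin{proof}
Pass to a subsequence along which $v_j(\,\cdot\pm R_j)$ converges weakly to $v_\pm$. Translating the equation and taking weak limits gives $\bD_xv=y$. By \eqref{eq:superpose} we may subtract $S_jv$ from $v_j$, and so assume that $v=0$ and $y=0$.

By \eqref{eq:symbol}, the Hankel operator at $S_jx_j$ is, up to an error tending to zero in norm, the sum of two fixed compact operators conjugated by the translations through $\pm R_j$. Both translated sequences tend weakly to zero, so the Hankel term in \eqref{eq:estimate} tends to zero. Hence $\|v_j\|\to0$.
\end{proof}

For $x\in C$, let $W_{x,R}\subset H$ be the real orthogonal complement of $S_RK_x$. Let $q_R:Y\to Y/S_RV$ be the quotient map.

\begin{lemma}\label{lem:inverse}
For large $R$ and all $x\in C$, the operator $q_RD_{S_Rx}:W_{x,R}\to Y/S_RV$ is invertible, and its inverse is bounded independently of $x$ and $R$.
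\end{lemma}

\begin{proof}
For large $R$ the map $S_R$ is injective on $K_x$ and on $V$. By Lemma \ref{lem:fredholm} the operator therefore has index $4-\dim K_x+\dim V=0$. It remains to bound it from below.

If there is no such bound, we find $R_j\to\infty$, $x_j\to x$, unit vectors $v_j\in W_{x_j,R_j}$ and $y_j\in V$ with $D_{S_jx_j}v_j-S_jy_j\to0$. The $y_j$ are bounded by \eqref{eq:superpose}, so we may assume that they converge. Lemma \ref{lem:weak} gives $v_j-S_jv\to0$ with $v\in K_x$. Now $v$ is a limit of vectors in $K_{x_j}$, and $v_j$ is orthogonal to $S_jK_{x_j}$. Hence $v_j\to0$, a contradiction.
\end{proof}

It follows that $S_RV$ is sufficient over $S_RC$, and that orthogonal projection maps $D_{S_Rx}^{-1}(S_RV)$ isomorphically onto $S_RK_x$. Adding $TL$ and subtracting the trivial bundles $V\oplus\C^2\cong S_RV\oplus\C^2$, we obtain an isomorphism
\begin{equation}\label{eq:index}
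S_R^*\ind F_{2,R}\cong\ind F_\infty\qquad\text{over }C.
\end{equation}

\subsection{Nonlinear gluing}

\begin{lemma}[Convergence]\label{lem:converge}
Let $R_j\to\infty$, and let $(c_j,f_j)$ be a zero of $F_{2,R_j}$. After passing to a subsequence, there is $x=(c,f_+,f_-)\in Z$ with $c_j\to c$ and $f_j-S_j(f_+,f_-)\to0$ in $H$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Uniform convergence.} Let $u_j$ be the corresponding discs. The product $(1-\kappa_+)(1-\kappa_-)$ tends to zero uniformly on $\HH$, and the total area is two. So the balancing conditions imply that $\int\kappa_\pm\,d\mu_{f_j}\to1$ for both signs.

Apply Gromov compactness to the two sequences $u_j(\,\cdot\pm R_j)$. The limit measures $\mu^\pm$ on $\overline\HH\cup\{\infty\}$ have mass two and satisfy $\int\kappa\,d\mu^\pm=1$. Hence neither is concentrated at $\infty$. Their masses away from $\infty$ are positive integers with sum at most two, so both equal one. The part of $\mu^\pm$ away from $\infty$ therefore integrates $\kappa$ to zero, and it cannot be a boundary atom. It is the area measure of a balanced Maslov two disc $u_\pm$.

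These two discs account for all the area. So the Gromov limit, with $\infty$ as a marked point, consists of $u_+$ and $u_-$ attached at their points at infinity to a constant component. In particular $u_+(\infty)=u_-(\infty)=:c$. Moreover, given $\epsilon>0$ there is $\rho$ such that, for large $j$, the map $u_j$ is within $\epsilon$ of $c$ outside the half-discs of radius $\rho$ about $\pm R_j$ \cite{Frauenfelder}. Put $f_\pm=u_\pm|_\R-c$ and $v_j=f_j-S_j(f_+,f_-)$. Then $x\in Z$, $c_j\to c$ and $\|v_j\|_\infty\to0$.

\textbf{Step 2: Convergence in $H$.} Let $x_j=(c_j,f_+,f_-)$. Taylor's formula and the product rule give
$$\|A(c_j,f_j)-A(S_jx_j)-D_{S_jx_j}v_j\|\leq\mathrm{const}\,\|v_j\|_\infty\|v_j\|.$$
Here $A(c_j,f_j)=0$, and $A(S_jx_j)\to0$ by \eqref{eq:superpose}. Suppose that $\|v_j\|$ is bounded away from zero along a subsequence. Then the unit vectors $\hat v_j=v_j/\|v_j\|$ satisfy $D_{S_jx_j}\hat v_j\to0$, and Lemma \ref{lem:weak} gives $\hat v_j-S_jv\to0$ for some $v$. Since $\|\hat v_j\|_\infty\to0$, we must have $v=0$. This contradicts $\|\hat v_j\|=1$.
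\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
For large $R$, the cycle $S_R:M\to\B_2$, with the tangential data given by \eqref{eq:index}, is bordant to a fundamental cycle of $F_{2,R}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The gluing map.} For $x\in\T$ we have $q_RA(S_Rx)\to0$ uniformly. Apply the implicit function theorem, with the uniform bounds of Lemma \ref{lem:inverse}. There is $\delta>0$ such that, for large $R$ and every $x\in\T$, there is a unique $w_R(x)\in W_{x,R}$ of norm less than $\delta$ for which
$$\mathcal G_R(x):=S_Rx+w_R(x)\in A^{-1}(S_RV).$$
Here the addition is in the $H$ coordinate, so $\mathcal G_R$ commutes with projection to $L$. The map $w_R$ is smooth, and $w_R\to0$ uniformly.

At every point of the segment from $S_Rx$ to $\mathcal G_R(x)$ the operator $q_RD$ is still invertible on $W_{x,R}$. By \eqref{eq:superpose}, its kernel is the graph of a linear map $S_RK_x\to W_{x,R}$ whose norm tends to zero. For $v\in K_x$, the vector $d\mathcal G_R(v)$ lies in this kernel at $\mathcal G_R(x)$. Differentiating the condition $w_R(x)\perp S_RK_x$ shows that its projection to $S_RK_x$ is $S_Rv+O(\|w_R\|\,\|v\|)$. Thus
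\begin{equation}\label{eq:C1}
d\mathcal G_R|_{K_x}-S_R|_{K_x}\to0\quad\text{uniformly in }x.
\end{equation}
Since $S_R$ is asymptotically isometric, \eqref{eq:C1} shows that $\mathcal G_R$ is an immersion, and is injective on balls of a fixed radius in the fibers over $L$. It separates points that are further apart because $w_R\to0$. Comparing dimensions, $\mathcal G_R$ maps the interior of $\T$ diffeomorphically onto an open subset of the regular part of $A^{-1}(S_RV)$.

\textbf{Step 2: Surjectivity.} We claim that this open set contains all the zeros of $F_{2,R}$ when $R$ is large. Otherwise, take a sequence of zeros $(c_j,f_j)$ outside it, and let $x\in Z$ be given by Lemma \ref{lem:converge}. Choose $x_j$ in the fiber of $\T$ over $c_j$ so as to minimize the distance from $S_jx_j$ to $(c_j,f_j)$. Since $\T\to L$ is a submersion at $x$, this distance tends to zero, and then $x_j\to x$ by \eqref{eq:superpose}. So $x_j$ is an interior point, and the difference $(c_j,f_j)-S_jx_j$ is orthogonal to $S_jK_{x_j}$. By uniqueness it equals $w_{R_j}(x_j)$, a contradiction.

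\textbf{Step 3: Comparison of cycles.} By Step 2, a fundamental cycle of $F_{2,R}$ can be computed from the map
$$F_{2,R}\circ\mathcal G_R:\T\to S_RV\oplus\C^2\cong V\oplus\C^2.$$
This map converges uniformly to $F_\infty|_\T$, which has no zeros on the frontier of $\T$. The linear homotopy between them shows that $\mathcal G_R:M\to\B_2$ is bordant to a fundamental cycle. Finally, move $\mathcal G_R$ to $S_R$ along the segments of Step 1. Orthogonal projection identifies the kernel bundle along these segments with $S_RK_x$, and by \eqref{eq:C1} the tangential data are carried to data homotopic to \eqref{eq:index}.
\end{proof}

\subsection{Discarding the non-central classes}

\begin{proof}[Proof of Proposition \ref{prop:split}]
The components of $\bB$ are indexed by pairs $(g_+,g_-)$ of Maslov two elements of $\pi_1(L)$, up to simultaneous conjugation. The map $S_R$ sends such a component to $\B(g_-g_+)$. If $g_-g_+=t^2$, then either $g_+=g_-=t$, or neither of them equals $t$.

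We claim that the part of $M$ in a component of the second kind is null-bordant. Up to bordism, it is a union of components of the fiber product of two cycles $M_\pm\to\B(g_\pm)$. By [\textbf C3], each composite
$$\B(g_\pm)\xrightarrow{\ p\ }L\xrightarrow{\ h\ }S^1\times N\longrightarrow N$$
factors up to homotopy through a torus of dimension less than $\frac12\dim N$. Two such tori are disjoint in $N$ when in general position. Since $h$ is a homeomorphism, the maps $M_\pm\to L$ are homotopic to smooth maps with disjoint images. These homotopies lift to $\B(g_\pm)$, because $p$ is a fiber bundle. They do not change the bordism class of the fiber product in $\bB$, and they make the fiber product empty. This proves the claim.

The component $(t,t)$ projects to $L$ by a homotopy equivalence, and the part of $M$ in it gives the normal map $p_1\times_Lp_1$. Choose the compact set $C$ to contain the finitely many null-bordisms just found, and also the compact set of Remark \ref{rem:compact} for the component $(t,t)$. By \eqref{eq:index}, the map $S_R$ carries the null-bordisms to null-bordisms in $\B(t^2)$. As $S_R$ commutes with projection to $L$, the proposition follows from Lemma \ref{lem:glue}.
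\end{proof}

\section{Smooth Structures and Lagrangian Embeddings}\label{sec:proof}

We now combine the two computations. After that, we construct manifolds to which the obstruction applies.

\subsection{Proof of the obstruction}\label{ssec:obstruction}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
By Lemma \ref{lem:degree} and Proposition \ref{prop:split}, both $p_1$ and $p_2$ have degree $\pm1$, and (N1) gives $\eta(p_2)=2\eta(p_1)$. Put $e_k=\eta(h\circ p_k)\in[L_0,G/O]$. By (N3) we have $e_k=\eta(h)+(h^{-1})^*\eta(p_k)$, so
\begin{equation}\label{eq:key}
\eta(h)=2e_1-e_2.
\end{equation}
Proposition \ref{prop:rotation}, with (N2) and (N3), gives $\alpha_k^*\pr^*e_k=\pr^*e_k$ on $S^1\times L_0$. Restrict this along $(\theta,y)\mapsto(\theta,0,y)$. We obtain $c_k^*e_k=c_0^*e_k$, where $c_k:L_0\to L_0$ is the map $(\theta,y)\mapsto(k\theta,y)$. Now $c_k^*$ is the identity on the first summand of \eqref{eq:split} and is multiplication by $k$ on the second. Hence
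$$\tau(e_1)=0,\qquad 2\tau(e_2)=0,$$
and \eqref{eq:key} gives $2\tau(\eta(h))=0$.
\end{proof}

\subsection{Arithmetic manifolds}

\begin{lemma}\label{lem:N}
Let $n\geq6$, $r=\lfloor n/2\rfloor-1$ and $q\geq1$. There is a manifold $N$ of dimension $n-1$ satisfying \emph{[\textbf C1--3]}, together with homomorphisms
$$\Z^r\to\pi_1(N)\to(\Z/q)^r$$
whose composite is reduction modulo $q$.
\end{lemma}

\begin{proof}
Write $n-1=2r_1+3r_2$ with $r_2\in\{1,2\}$. Then $r=r_1+r_2\geq2$ and $2r<n-1$. Take a number field with $r_1$ real and $r_2$ complex places, and a quaternion division algebra over it that splits at all infinite places. The norm one units of an order $\mathfrak o$ form an irreducible cocompact lattice in $SL_2(\R)^{r_1}\times SL_2(\C)^{r_2}$ \cite{Borel}. For a torsion-free subgroup $\Gamma$ of finite index, let
$$N=\Gamma\backslash\big((\mathbf H^2)^{r_1}\times(\mathbf H^3)^{r_2}\big),$$
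where $\mathbf H^d$ is hyperbolic space. This is a closed aspherical manifold of dimension $n-1$.

Since $r\geq2$, Margulis' normal subgroup theorem \cite{Margulis} shows that $\Gamma$ has finite abelianization, which is [\textbf C2]. A non-trivial element of $\Gamma$ is not central in the algebra, so its centralizer lies in a quadratic subfield and is abelian. By the flat torus theorem it is free abelian of rank at most $r$, which is [\textbf C3].

By Okun's theorem \cite{Okun}, which builds on Deligne--Sullivan \cite{DS}, some finite cover of $N$ has a map to the compact dual $(S^2)^{r_1}\times(S^3)^{r_2}$ that pulls back the stable tangent bundle to the stable tangent bundle. Replacing $\Gamma$ by the corresponding subgroup, we get [\textbf C1]. All three conditions continue to hold for subgroups of finite index in $\Gamma$.

A cocompact lattice of real rank $r$ contains a subgroup $\Delta\cong\Z^r$ \cite{PR}. In our case $\Delta$ consists of units of a number field. By Chevalley's theorem \cite{Chevalley}, every subgroup of finite index in $\Delta$ contains a congruence subgroup. So there is an integer $l$ such that the principal congruence subgroup $\Gamma(l)=\Gamma\cap(1+l\mathfrak o)$ meets $\Delta$ inside the subgroup $\Delta^q$ of $q$-th powers. Replace $\Gamma$ by $\Delta\,\Gamma(l)$, and use the homomorphism
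$$\Delta\,\Gamma(l)\to\Delta/(\Delta\cap\Gamma(l))\to\Delta/\Delta^q.$$
This proves the lemma.
\end{proof}

\subsection{Applications}

Whether a closed, connected, stably parallelizable manifold is parallelizable depends only on its dimension and its mod two Betti numbers \cite{BK}. The product $L_0=S^1\times N$ is parallelizable. Hence every stably parallelizable smoothing of $L_0$ satisfies [\textbf C4].

\begin{proof}[Proof of Corollary \ref{cor:sum}]
Homotopy spheres are stably parallelizable, and so is $L=L_0\#\Sigma$ \cite{KM}. The normal invariant of the standard homeomorphism $h:L\to L_0$ is the pullback of $\eta(\Sigma)\in\pi_n(G/O)$ under the map $L_0\to S^n$ that collapses the complement of a ball. We may take the ball disjoint from $\{0\}\times N$, so $\eta(h)$ equals its circle component.

The top cell of $L_0$ splits off stably, because $L_0$ is parallelizable. As $G/O$ is an infinite loop space, the pullback $\pi_n(G/O)\to[L_0,G/O]$ is injective. The kernel of $\eta:\Theta_n\to\pi_n(G/O)$ is $bP_{n+1}$ \cite{KM}. Thus $2\tau(\eta(h))\neq0$, and Theorem \ref{thm:obstruction} excludes an embedding into $\C^n$.

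A Lagrangian embedding of $L$ into $T^*L_0$ could be rescaled into a Weinstein neighborhood of $L_0\subset\C^n$. So it is excluded as well.
\end{proof}

To reach every dimension $n\geq10$, we spread the exotic spheres of dimensions $10$ and $13$ along a torus in $N$. Let $B_k$ be the classifying space of $(\Z/3^k)^r$. Reduction gives maps $T^r\to B_{k+1}\to B_k$.

\begin{lemma}\label{lem:torus}
Let $E$ be a spectrum with finitely many non-zero homotopy groups, each a finite $3$-group, and fix $i\in\Z$. For large $k$, the map $E_i(T^r)\to E_i(B_k)$ is injective and the map $E^i(B_k)\to E^i(T^r)$ is onto.
\end{lemma}

\begin{proof}
The ring $H^*(B_k;\F_3)$ is the tensor product of an exterior algebra on $r$ classes of degree one and a polynomial algebra on $r$ classes of degree two. The latter classes can be chosen to pull back to zero on $B_{k+1}$. Therefore
$$\varinjlim E^*(B_k)\cong E^*(T^r),\qquad E_*(T^r)\cong\varprojlim E_*(B_k)$$
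when $E$ is the Eilenberg--MacLane spectrum of $\F_3$. A general $E$ is a finite extension of shifts of this spectrum. All the groups are finite in each degree, so both limits are exact, and the five lemma gives the same isomorphisms for $E$. The lemma follows because $E_i(T^r)$ and $E^i(T^r)$ are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathsf{top}$ and $\mathsf{g/o}$ be the connective spectra of the infinite loop spaces $S\Top$ and $G/O$. The composite $S\Top\to\Top/O\to G/O$ comes from a map $\mathsf{top}\to\mathsf{g/o}$, and both spectra have finitely generated homotopy groups \cite{KS,MM}. For $d=10$ and $d=13$ we have
$$\pi_d(S\Top)\cong\Theta_d\cong\pi_d(G/O),$$
and these groups are $\Z/6$ and $\Z/3$ respectively \cite{KM}. Let $\sigma_d\in\pi_d(S\Top)$ have order three. Its image in $\pi_d(G/O)$ is not divisible by three.

Take $N$ from Lemma \ref{lem:N} with $q=3^k$, where $k$ is large enough for the use of Lemma \ref{lem:torus} below. The map $T^r\to B_k$ then factors through $N$ up to homotopy. We claim that there is a class
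$$x\in\mathsf{top}^{-1}(N)=[S^1\wedge N_+,S\Top]$$
with $3x=0$ and with non-zero image in $(\mathsf{g/o})^{-1}(N)$.

\textbf{Case 1: $10\leq n\leq19$.} Put $d=10$ if $n\leq12$, and $d=13$ otherwise. Then $j=n-d$ satisfies $0\leq j\leq r$. Let $E$ be the cofiber of multiplication by three on $\mathsf{g/o}$, with its homotopy groups above degree $n$ killed. The torus $T^r$ is stably a wedge of spheres, and a framed coordinate subtorus $T^j$ gives one of the summands. So $[T^j]\cdot\sigma_d\in\mathsf{top}_n(T^r)$ has non-zero image in $E_n(T^r)$. By Lemma \ref{lem:torus} it stays non-zero in $E_n(B_k)$, and hence in $(\mathsf{g/o})_n(N)$. A stable framing of $N$ gives a duality between homology in degree $n$ and cohomology in degree $-1$, natural in the coefficient spectrum. Let $x$ be dual to the image of $[T^j]\cdot\sigma_d$ in $\mathsf{top}_n(N)$.

\textbf{Case 2: $n\geq20$.} Now $r\geq9$. Let $E'$ be the fiber of multiplication by three on $\mathsf{top}$, and let $E$ be obtained from $E'$ by killing the homotopy groups above degree $n+1$. The two spectra have the same cohomology in degree $-1$ on complexes of dimension at most $n-1$. Lift $\sigma_{10}$ to $\pi_{10}(E')$ and pull it back along the projection and collapse $T^r\to T^9\to S^9$. This gives a class in $E^{-1}(T^r)$, which extends to $B_k$ by Lemma \ref{lem:torus}. Pull the extension back to $E^{-1}(N)=(E')^{-1}(N)$, and let $x$ be its image in $\mathsf{top}^{-1}(N)$. Then $3x=0$. The image of $x$ in $(\mathsf{g/o})^{-1}(N)$ is non-zero, because its restriction to $T^r$ is non-zero by the stable splitting.

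This proves the claim. By smoothing theory \cite{KS}, the image of $x$ in $[L_0,\Top/O]$ is represented by a homeomorphism $h:L\to L_0$ from a smooth manifold. Its image in $[L_0,BO]$ is the difference of the stable tangent bundles, and this vanishes because the class comes from $S\Top$. So $L$ is stably parallelizable, and hence parallelizable. The normal invariant $\eta(h)$ is the image of $x$ in $[L_0,G/O]$. It equals its circle component and has order three. By Theorem \ref{thm:obstruction}, $L$ has no Lagrangian embedding into $\C^n$, while $L_0$ has one.
\end{proof}

\end{document}
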